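\documentclass{amsart}

\usepackage{amssymb, amsmath, amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{mainthm}{Main Theorem}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\WW}{\mathbb{W}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\sv}{\mathsf{v}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
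\newcommand{\ev}{\mathrm{ev}}

\begin{document}

\title[Gromov-Witten invariants and Demazure modules]{Gromov-Witten invariants for $G/B$ and\\ Demazure modules of weight $\rho$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every 3-pointed genus zero Gromov-Witten invariant of $G/B$ is the dimension of an intersection of three Demazure modules of weight $\rho$. More generally, every coefficient of every structure constant of the $T$-equivariant quantum $K$-theory of $G/B$ is, up to the expected sign, the dimension of an explicit quotient of such an intersection.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a simply-connected simple complex Lie group of rank $n$, with Borel subgroup $B$ and Weyl group $W$. In the small quantum cohomology ring of the flag variety $G/B$, the Schubert classes multiply according to
$$\sigma^u\star\sigma^v=\sum_{w,\lambda}N_{u,v}^{w,\lambda}\,q_\lambda\,\sigma^w,$$
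where $\lambda$ runs over the nonnegative part of the coroot lattice. The \textit{quantum Schubert structure constant} $N_{u,v}^{w,\lambda}$ is a Gromov-Witten invariant: it counts rational curves meeting three Schubert varieties. The quantum $K$-theory ring, with its basis of Schubert structure sheaves $\cO^u$, has a larger family of structure constants, which contains these numbers. Both rings also have torus-equivariant versions.

Leung and Li \cite{LL} gave an explicit formula for $N_{u,v}^{w,\lambda}$ in all Lie types, using Peterson's isomorphism with the homology of the based loop group \cite{LS}; a recursive algorithm had been found by Mihalcea \cite{Mi2}. Their formula is a sum of rational functions of the simple roots. Its terms have both signs, and it shows neither that the sum is an integer nor that it is nonnegative. The formulas that come from the $K$-theoretic Peterson isomorphism \cite{LLMS}, \cite{Ka2}, \cite{Ku} also involve signs.

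For $G=SL(n+1,\C)$ and $\lambda=0$, three nonnegative formulas have appeared recently. Spink and Tewari \cite{ST} use Kostant's harmonic forms to write the constant as a sum of squares with positive rational weights. Lam \cite{La}, building on work of Watanabe \cite{Wa}, shows that it is the rank of an explicit matrix, and counts the rows that are independent of the preceding ones. Hodges and Yin \cite{HY} give a counting rule that places it in $\#\mathrm{P}$.

In this article we give a formula that is manifestly a nonnegative integer, in all types and all degrees, and that extends to equivariant quantum $K$-theory. As in Lam's rule, the answer is a dimension computed by linear algebra. All the linear algebra takes place in one representation: the global Weyl module $\XX$ of $\g[z,z^{-1}]$ whose highest weight $\rho$ is the sum of the fundamental weights. It has extremal vectors $\sv_w$ for $w\in W$ and commuting automorphisms $z_1,\dots,z_n$ (see section \ref{sec:expl}). Its \textit{Demazure modules} include
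$$D^u=\cU(\bb^-\oplus z\g[z])\,\sv_u,\qquad D_{w,\lambda}=\cU(\bb\oplus z^{-1}\g[z^{-1}])\,z^\lambda\sv_w .$$
Let $\tau$ be the substitution $z\mapsto z-1$, and let $g$ be a general unipotent element of $B$. We consider the finite dimensional space
$$\cV_{u,v}^{w,\lambda}=D^u\cap g\tau D^v\cap D_{w,\lambda}$$
and its subspace
\begin{equation}\label{eq:bd}
\partial\cV_{u,v}^{w,\lambda}=\sum_{u\overset{\beta}{\to}u'}z^\beta\,\cV_{u',v}^{w,\lambda-\beta}+\sum_{v\overset{\beta}{\to}v'}(z-1)^\beta\,\cV_{u,v'}^{w,\lambda-\beta}.
\end{equation}
The sums run over the edges of weight $\beta\preccurlyeq\lambda$ that leave $u$, respectively $v$, in the quantum Bruhat graph.

\begin{mainthm}
Let $u,v,w\in W$ and $\lambda\in Q^\vee$, $\lambda\succcurlyeq0$.
\begin{enumerate}
\item If $\langle\lambda,2\rho\rangle=\ell(u)+\ell(v)-\ell(w)$, then
$$N_{u,v}^{w,\lambda}=\dim\big(D^u\cap g\tau D^v\cap D_{w,\lambda}\big).$$
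\item With no condition on the lengths, the coefficient of $q_\lambda\cO^w$ in the product $\cO^u\star\cO^v$ in the quantum $K$-theory of $G/B$ is
$$(-1)^{\ell(u)+\ell(v)-\ell(w)}\,\dim\big(\cV_{u,v}^{w,\lambda}/\partial\cV_{u,v}^{w,\lambda}\big).$$
\end{enumerate}
\end{mainthm}

The equivariant structure constants are polynomials. Theorem \ref{thm:main} computes each of their coefficients by the same formula, after a simple modification of the weight spaces. Through the comparison formula \cite{Wo}, part (1) also gives the quantum Schubert structure constants of every $G/P$. Through \cite{LS} and \cite{Ka2}, the theorem gives the Pontryagin products on the homology and the $K$-homology of the based loop group.

For $G=SL(2,\C)$ and $u=v=s_1$, $w=1$, $\lambda=\alpha_1^\vee$, the intersection consists of the vector polynomials $ae_2+bze_1$ whose value at $z=1$ lies on a general line. It has dimension one, in agreement with $\sigma^{s_1}\star\sigma^{s_1}=q_1$. For any $G$ and $\lambda=0$, the theorem reads off classical Schubert calculus from the relative position of three Demazure filtrations on the irreducible representation $V(\rho)$. The choice of weight cannot be improved. In rank at least two, $\rho$ is the least dominant weight for which (1) holds, and the only one for which both (1) and (2) hold (Proposition \ref{prop:sharp}).

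The signs themselves are known. They are due to Mihalcea \cite{Mi1} in equivariant quantum cohomology, and to Brion \cite{Br} and Anderson, Griffeth and Miller \cite{AGM} in $K$-theory. In equivariant quantum $K$-theory they were recently established by Buch, Chaput, Mihalcea and Perrin \cite{BCMP} and in \cite{Pos}, by vanishing theorems on spaces of stable maps. We use the mixing spaces of \cite{AGM}, and Proposition \ref{prop:van}(2) below is the vanishing theorem of \cite{BCMP}, \cite{Pos}, proved with the nef and big divisor of \cite{BCMP}. Our contribution is to compute the one cohomology group that survives. We show that the top forms on the space of stable maps, with logarithmic poles along the boundary and along the Schubert divisors at the three marked points, are exactly the sections of $\cO(\rho)$ on the space of quasi-maps. Kato \cite{Ka1} described these sections by Demazure modules, following work of Braverman and Finkelberg \cite{BF}. We then show that the linear span of a triple intersection is the intersection of the three linear spans.

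One would most like a rule in all types and degrees whose objects can be recognized in polynomial time, as in \cite{HY}. We do not obtain this. Our spaces are exponentially large in the rank, and our matrices, unlike Lam's, contain general parameters.

Section 2 fixes the notation. Section 3 relates logarithmic forms to Demazure modules. Section 4 states and proves the equivariant form of the Main Theorem, and section 5 contains examples. Four lemmas are proved in the appendix.

\section{Notations}

\subsection{Notations}
\begin{enumerate}
\item[$B,B^-$:] opposite Borel subgroups of $G$; $U$ is the unipotent radical of $B$. The Lie algebras of $G,B,B^-,U$ are $\g,\bb,\bb^-,\nn$, and $\cU(\cdot)$ is the enveloping algebra.
\item[$T$:] the quotient of $B\cap B^-$ by the center of $G$.
\item[$R^+$:] the positive roots; $\alpha_1,\dots,\alpha_n$ are the simple roots, $E_\alpha$ are root vectors, $s_\alpha$ are the reflections, and $s_i=s_{\alpha_i}$.
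\item[$\varpi_i,\rho$:] the fundamental weights and their sum; $V(\mu)$ is the irreducible representation of highest weight $\mu$.
\item[$Q^\vee$:] the coroot lattice. For $\beta=\sum b_i\alpha_i^\vee$ we put $|\beta|=\sum b_i$, and $\beta\succcurlyeq0$ means that all $b_i\geq0$.
\item[$X$:] $G/B$, with Schubert varieties $X_w=\overline{BwB/B}$ and $X^u=\overline{B^-uB/B}$; $w_0\in W$ is the longest element.
\item[$\xi_Y$:] for a Schubert variety $Y$, the ideal in $\cO_Y$ of the complement of the open cell.
\item[$L_\mu$:] the line bundle on $X$ with $H^0(L_\mu)=V(\mu)^*$ for dominant $\mu$.
\item[$d$:] $\ell(w)+2|\lambda|-\ell(u)-\ell(v)$.
\end{enumerate}

\subsection{Some more explanations}\label{sec:expl}

Let $M$ be the stack of genus zero stable maps to $X$ of degree $\lambda$ with three marked points, labelled $0,1,\infty$. It is a smooth irreducible Deligne-Mumford stack of dimension $\dim X+2|\lambda|$, with projective coarse space, and its boundary $\Delta$ has normal crossings \cite{FP}, \cite{KP}. The marked points identify one component of each domain with $\PP^1$; we call the others bubbles. For $\beta\neq0$ and $p\in\{0,1,\infty\}$, let $\Delta_{p,\beta}$ be the divisor whose general point has one bubble, of degree $\beta$, carrying the marked point $p$. Let $\Delta_{*,\beta}$ be the corresponding divisor with an unmarked bubble. With $\Delta_p=\sum_\beta\Delta_{p,\beta}$ we have $\Delta=\Delta_0+\Delta_1+\Delta_\infty+\Delta_*$.

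The structure constants of $QH_T^*(X)$ are the polynomials
$$\tilde N_{u,v}^{w,\lambda}=\int_M\ev_0^*[X^u]\cdot\ev_1^*[X^v]\cdot\ev_\infty^*[X_w]\in\mathbb{Z}[\alpha_1,\dots,\alpha_n]$$
of degree $-d$, where $\alpha=c_1^T(\C_\alpha)$. For $d=0$ this is $N_{u,v}^{w,\lambda}$. The structure constants of $QK_T(X)$ are (see \cite[section 5]{BM})
\begin{equation}\label{eq:K}
K_{u,v}^{w,\lambda}=\chi_T\big(M,\ [\cO(-\Delta_\infty)]\cdot\ev_0^*[\cO_{X^u}]\cdot\ev_1^*[\cO_{X^v}]\cdot\ev_\infty^*[\xi_{X_w}]\big).
\end{equation}
For $J=\sum j_i\alpha_i$ with integers $j_i\geq0$, we put $|J|=\sum j_i$ and define integers $K_{u,v}^{w,\lambda}[J]$ by the power series expansion
$$(-1)^dK_{u,v}^{w,\lambda}=\sum_JK_{u,v}^{w,\lambda}[J]\prod_i(e^{-\alpha_i}-1)^{j_i}.$$

The \textit{quantum Bruhat graph} has vertex set $W$. For $\gamma\in R^+$ it has an edge $u\to us_\gamma$ of weight $0$ if $\ell(us_\gamma)=\ell(u)+1$, and one of weight $\gamma^\vee$ if $\ell(us_\gamma)=\ell(u)+1-2|\gamma^\vee|$. The weight of a path is the sum of the weights of its edges. For every $u$ and $i$, the loop $u\to us_i\to u$ has weight $\alpha_i^\vee$.

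The module $\XX$ is generated over $\g[z,z^{-1}]$ by a vector $\sv$ of weight $\rho$, with the relations
$$\nn[z,z^{-1}]\,\sv=0,\qquad E_{-\alpha_i}^2\sv=0\quad(1\leq i\leq n).$$
We use the following known facts \cite{CP}, \cite{FL}, \cite{Na}, \cite{Ka1}. The module $\XX$ is integrable and is the extremal weight module of weight $\rho$. It has commuting automorphisms $z_i$ with $z_i^k\sv=(\alpha_i^\vee\otimes z^k)\sv$. Its subspace $\WW=\cU(\g[z])\sv$ has the analogous presentation over $\g[z]$. Hence there is a linear automorphism $\tau$ of $\WW$ that fixes $\sv$ and is compatible with the automorphism $z\mapsto z-1$ of $\g[z]$. It commutes with $\g$.

For $\beta=\sum b_i\alpha_i^\vee$ we write $(z-a)^\beta=\prod(z_i-a)^{b_i}$. We put $\sv_w=\dot w\sv$ for a representative $\dot w\in G$, define $D^u\subset\WW$ and $D_{w,\lambda}\subset\XX$ as in the introduction, and set $\WW_\lambda=\WW\cap D_{w_0,\lambda}$.

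For the equivariant coefficients we fix $J$, and let $\cP$ be the polynomial ring in variables $y_{i,k}$ of degree $\alpha_i$, where $1\leq i\leq n$ and $0\leq k\leq j_i$.

\begin{defn}\label{def:J}
For a subspace $D\subset\XX$ that is the sum of its weight spaces ${}_\mu D$, put
$$D[J]=\bigoplus_\mu{}_\mu D\otimes(\cP_{\rho-J-\mu})^*.$$
Fix an order on $R^+$. For $\theta=(\theta_\alpha)\in\Theta=\bigoplus_{\alpha\in R^+}\cP_\alpha$, let $g$ be the operator $\prod_\alpha\exp(E_\alpha\otimes\theta_\alpha^*)$ on $\XX[J]$, where $\theta_\alpha^*$ is the transpose of multiplication by $\theta_\alpha$. Put
$$\cV_{u,v}^{w,\lambda}[J]=D^u[J]\cap g\tau\big(D^v[J]\big)\cap D_{w,\lambda}[J],$$
and define $\partial\cV_{u,v}^{w,\lambda}[J]$ from these spaces by \eqref{eq:bd}. Here $\tau$ and the $z_i$ act on the first tensor factor.
\end{defn}

If $J=0$, then every graded piece of $\cP$ is spanned by one monomial. Thus $D[0]=D$, and $g$ becomes an arbitrary element of $U$.

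\section{Logarithmic forms on the space of stable maps}

The main result of this section is Proposition \ref{prop:forms}. It computes the sections of the $G$-equivariant line bundle
$$\cK=\omega_M(\Delta)\otimes\ev_0^*L_\rho\otimes\ev_1^*L_\rho\otimes\ev_\infty^*L_\rho .$$

\subsection{Quasi-maps and Demazure modules}

A \textit{quasi-map} of degree $\lambda$ consists of finitely many defects $\beta_a\succcurlyeq0$ at points $a\in\PP^1$ and a map $f:\PP^1\to X$ of degree $\lambda-\sum\beta_a$. Choose $h\in G(\C[z])$ with $f=hB$ on $\mathbb{A}^1$. The vector
\begin{equation}\label{eq:vec}
[f]=\prod_{a\neq\infty}(z-a)^{\beta_a}\,h\,\sv\ \in\WW
\end{equation}
depends, up to a scalar, only on the quasi-map. Drinfeld's compactification realizes the quasi-maps of degree $\lambda$ as an irreducible closed subvariety of
$$\prod_i\PP\big(V(\varpi_i)\otimes\C[z]_{\leq\langle\lambda,\varpi_i\rangle}\big).$$
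Let $Q_\lambda$ be its normalization, and let $\cO(\sum m_i\varpi_i)$ be the pullback of $\cO(m_1,\dots,m_n)$ to $Q_\lambda$. It is ample when all $m_i>0$.

\begin{thm}[Kato \cite{Ka1}]\label{thm:kato}
The points of $Q_\lambda$ are the quasi-maps of degree $\lambda$. The assignment \eqref{eq:vec} is a morphism $Q_\lambda\to\PP(\WW_\lambda)$, and it identifies $\WW_\lambda^*$ with $H^0(Q_\lambda,\cO(\rho))$. Among the maps $f:\PP^1\to X$ of degree $\lambda$,
\begin{enumerate}
\item those with $f(0)\in X^u$ give vectors $[f]$ spanning $D^u\cap\WW_\lambda$;
\item those with $f(\infty)\in X_w$ give vectors $[f]$ spanning $D_{w,\lambda}\cap\WW$.
\end{enumerate}
\end{thm}

In the language of \cite{Ka1}, $Q_\lambda$ and the closures of these two loci are Richardson varieties of the semi-infinite flag manifold. It is proved there that such varieties are irreducible and normal, and that their sections of a regular dominant weight are dual to the intersection of two opposite Demazure modules.

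By \eqref{eq:vec}, $\tau$ takes $[f]$ to the vector of the map $z\mapsto f(z-1)$. So $\tau$ preserves $\WW_\lambda$, and the maps with $f(1)\in X^v$ give vectors spanning $\tau D^v\cap\WW_\lambda$.

\subsection{The canonical class}

Contracting the bubbles to defects gives a birational morphism $\psi:M\to Q_\lambda$ \cite{Gi}. Put $\cL_\mu=\psi^*\cO(\mu)$. The following lemma is proved in section \ref{app:can}. See \cite{BF} for a related computation of discrepancies.

\begin{lemma}\label{lem:can}
The following hold on $M$.
\begin{enumerate}
\item $\cL_\rho\cong\ev_p^*L_\rho\big(\sum_\beta|\beta|\Delta_{p,\beta}\big)$ for $p=0,1,\infty$.
\item There are a weight $\nu$ and an effective divisor $A'$ with support $\Delta$ such that $\cO(A')\cong\cL_\nu$.
\item $\cK\cong\cL_\rho(\Xi)$, where $\Xi=\sum_\beta(|\beta|-1)\Delta_{*,\beta}$.
\end{enumerate}
\end{lemma}

These isomorphisms are $G$-equivariant, since $G$ is connected and has no nontrivial characters.

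\begin{prop}\label{prop:forms}
$H^0(M,\cK)=H^0(M,\cL_\rho)=\WW_\lambda^*$.
\end{prop}

\begin{proof}
The image $\psi(\Delta_{*,\beta})$ has dimension at most $\dim Q_{\lambda-\beta}+1$, hence codimension at least $2|\beta|-1$. So $\Xi$ is effective and $\psi$-exceptional. As $Q_\lambda$ is normal, both spaces of sections equal $H^0(Q_\lambda,\cO(\rho))$. Now apply Theorem \ref{thm:kato}.
\end{proof}

\section{Explicit formula for the equivariant quantum $K$-theory of $G/B$}

In this section we prove the following theorem. The Main Theorem is the case $J=0$.

\begin{thm}\label{thm:main}
Let $u,v,w\in W$, $\lambda\succcurlyeq0$ and $J=\sum j_i\alpha_i$ with all $j_i\geq0$. The following hold for all $\theta$ in a dense open subset of $\Theta$.
\begin{enumerate}
\item If $|J|=-d$, then the coefficient of $\prod\alpha_i^{j_i}$ in $\tilde N_{u,v}^{w,\lambda}$ is $\dim\cV_{u,v}^{w,\lambda}[J]$.
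\item In all cases, $K_{u,v}^{w,\lambda}[J]=\dim\big(\cV_{u,v}^{w,\lambda}[J]/\partial\cV_{u,v}^{w,\lambda}[J]\big)$.
\end{enumerate}
\end{thm}

We construct the relevant Gromov-Witten varieties in section \ref{sec:gw}, compute their linear spans in section \ref{sec:span}, and finish the proof in section \ref{sec:proof}.

\subsection{Gromov-Witten varieties}\label{sec:gw}

Let $\EE=\prod_i(\C^{j_i+1}\setminus0)$, with coordinates $y_{i,k}$, and let $T$ act on the $i$-th factor by $\alpha_i$. Put
$$\PP=\EE/T=\prod_i\PP^{j_i},\qquad M_J=(\EE\times M)/T .$$
We regard $T$-equivariant sheaves on $\EE\times M$ as sheaves on $M_J$. The character $\C_{\alpha_i}$ gives the hyperplane bundle of $\PP^{j_i}$. Put $\cH=\cO_\PP(1,\dots,1)$ and $\cK_J=\cK\otimes\C_{\rho-J}$. The center of $G$ acts trivially on $\cK_J$. Proposition \ref{prop:forms} gives
\begin{equation}\label{eq:H0}
H^0(M_J,\cK_J)=\WW_\lambda[J]^*.
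\end{equation}

For $y\in\EE$ and $x\in\XX$ with weight components $x_\mu$, let $x[y]=\sum_\mu x_\mu\otimes\delta_y\in\XX[J]$, where $\delta_y$ is evaluation at $y$. The vectors $x[y]$ with $x\in D$ and $y\in\EE$ span $D[J]$. If $g(y)=\prod_\alpha\exp(\theta_\alpha(y)E_\alpha)\in U$, then
\begin{equation}\label{eq:g}
g\big(x[y]\big)=\big(g(y)x\big)[y].
\end{equation}
We call $[\psi(m)][y]$ the \textit{vector} of the point $(y,m)$ of $M_J$. It is defined up to a scalar. Every section \eqref{eq:H0} vanishes on $\Xi$. At a point outside $\Xi$, it vanishes exactly when it annihilates the vector of that point.

Define $T$-equivariant maps $\EE\times M\to X$ by
$$\epsilon_0=\ev_0,\qquad\epsilon_1(y,m)=g(y)^{-1}\ev_1(m),\qquad\epsilon_\infty=\ev_\infty .$$
For $T$-equivariant sheaves $\cF_p$ on $X$, let $\langle\cF_0,\cF_1,\cF_\infty\rangle$ be the sheaf $\bigotimes_p\epsilon_p^*\cF_p$ on $M_J$. In the positions $p=0,1$ a Schubert variety always means some $X^u$, and in the position $p=\infty$ it means some $X_w$.

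Let $Y_0,Y_1,Y_\infty$ be Schubert varieties. Choose Bott-Samelson resolutions $Z_p\to Y_p$, and let $\partial Z_p$ be the complement of the open cell. Let $\cY\subset M_J$ be the substack defined by $\epsilon_p\in Y_p$ for all $p$, and put
$$\cZ=\big((\EE\times M)\times_{X^3}(Z_0\times Z_1\times Z_\infty)\big)/T,\qquad r:\cZ\to M_J .$$
Let $\partial_p\subset\cZ$ be the preimage of $\partial Z_p$. We keep the names of divisors and line bundles when pulling them back to $\cZ$. The next lemma is a form of Kleiman's transversality theorem, and is proved in section \ref{app:tr}.

\begin{lemma}\label{lem:tr}
For general $\theta$, the following hold for all $Y_0,Y_1,Y_\infty$.
\begin{enumerate}
\item $\cZ$ is empty or smooth of pure dimension $\dim M_J-\sum\operatorname{codim}Y_p$, and $\Delta+\partial_0+\partial_1+\partial_\infty$ is a reduced normal crossing divisor on it.
\item $\cK_J\cong\omega_\cZ(\Delta+\partial_0+\partial_1+\partial_\infty)\otimes\cH$ on $\cZ$.
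\item Let each $\cF_p$ be the quotient of the ideals of two nested unions of Schubert varieties. Then $\langle\cF_0,\cF_1,\cF_\infty\rangle$ agrees with its derived version. In particular it is exact in each argument on such sheaves.
\item For $S\subset\{0,1,\infty\}$ one has $Rr_*\cO_\cZ(-\sum_{p\in S}\partial_p)=\langle\cF_0,\cF_1,\cF_\infty\rangle$, where $\cF_p=\xi_{Y_p}$ for $p\in S$ and $\cF_p=\cO_{Y_p}$ otherwise.
\end{enumerate}
\end{lemma}

We fix $\theta$ so that the lemma holds for $\lambda$ and all smaller degrees. By (4), $\cY$ is reduced and is the image of $\cZ$. By (1), the points of $\cY$ that have an irreducible domain and lie over the three open cells are dense in $\cY$.

\subsection{Linear spans}\label{sec:span}

We use the Kawamata-Viehweg theorem in the following form (see section \ref{app:kv}).

\begin{lemma}\label{lem:kv}
Let $\cZ$ be a smooth proper Deligne-Mumford stack over $\C$, generically a scheme, with projective coarse space. Let $A$ be an effective divisor whose support $F$ has normal crossings, and let $\cH$ be a line bundle. Suppose that $\cH+\delta A$ is nef and big on each component for all small rational $\delta>0$. Then $H^i(\omega_\cZ(F)\otimes\cH)=0$ for $i>0$.
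\end{lemma}

\begin{prop}\label{prop:van}
The following sheaves have no higher cohomology.
\begin{enumerate}
\item $\cK_J\otimes\langle\cF_0,\cF_1,\cF_\infty\rangle$, if each $\cF_p$ is the structure sheaf or the ideal sheaf of a Schubert variety, and at least one of them is a structure sheaf.
\item $\omega_\cZ(\Delta_\infty+\partial_\infty)\otimes\cH$.
\end{enumerate}
\end{prop}

\begin{proof}
The extremal weight section of $L_\rho$ that is nonzero on the open cell of $Y_p$ vanishes on $Z_p$ exactly along $\partial Z_p$. Pull its divisor back to $\cZ$ and add $\sum_\beta|\beta|\Delta_{p,\beta}$. The result is an effective divisor $A_p$ with support $\Delta_p+\partial_p$. By Lemma \ref{lem:can}(1), its line bundle is $\cL_\rho$ twisted by a character.

Let $A$ be $A_p$, or $A'+kA_p$ with $k$ large. Then $\cO(A)$ comes from a line bundle on $(\EE\times Q_\lambda)/T$ that is ample relative to $\PP$. So for small $\delta>0$, the class $\cH+\delta A$ comes from an ample class. The map $\cZ\to(\EE\times Q_\lambda)/T$ is injective outside the divisor of Lemma \ref{lem:tr}(1), and $\cZ$ is a scheme there. Hence $\cH+\delta A$ is nef and big on each component. By Lemma \ref{lem:kv}, both
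$$\omega_\cZ(\Delta_p+\partial_p)\otimes\cH\qquad\text{and}\qquad\omega_\cZ(\Delta+\partial_p)\otimes\cH=\cK_J\Big(-\sum_{q\neq p}\partial_q\Big)$$
have no higher cohomology. The first gives (2).

By Lemma \ref{lem:tr}(4), the second gives the vanishing for $\cK_J\otimes\langle\cF_0,\cF_1,\cF_\infty\rangle$ when $\cF_p=\cO_{Y_p}$ and $\cF_q=\xi_{Y_q}$ for $q\neq p$. Intersections of unions of Schubert varieties are reduced \cite[chapter 2]{BK}. Removing cells one at a time therefore filters the structure sheaf and the ideal sheaf of any Schubert variety by sheaves of the form $\xi_Y$. Now (1) follows from Lemma \ref{lem:tr}(3).
\end{proof}

From now on $(Y_0,Y_1,Y_\infty)=(X^u,X^v,X_w)$, and we write $\cY=\cY_{u,v}^{w,\lambda}$. We also drop $[J]$ from the spaces $\cV$.

\begin{prop}\label{prop:span}
Restriction of the sections \eqref{eq:H0} identifies $H^0(\cY,\cK_J)$ with the dual of $\cV_{u,v}^{w,\lambda}$. In particular, $\cV_{u,v}^{w,\lambda}$ is spanned by the vectors of the points of any dense subset of $\cY$.
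\end{prop}

\begin{proof}
Write $\cO=\cO_X$ and $\cO_p=\cO_{Y_p}=\cO/\cI_p$. Let $H(\cF_0,\cF_1,\cF_\infty)$ be the space of sections of $\cK_J\otimes\langle\cF_0,\cF_1,\cF_\infty\rangle$. Consider the restriction maps
\begin{gather*}
H(\cO,\cO,\cO)\to H(\cO_0,\cO,\cO)\to H(\cO_0,\cO_1,\cO)\to H(\cO_0,\cO_1,\cO_\infty),\\
H(\cO,\cI_1,\cO)\to H(\cO_0,\cI_1,\cO),\\
H(\cO,\cO,\cI_\infty)\to H(\cO_0,\cO,\cI_\infty)\to H(\cO_0,\cO_1,\cI_\infty).
\end{gather*}
For each arrow, the kernel of the underlying map of sheaves involves at most two of the $\cI_p$. Since $X$ is itself a Schubert variety, Proposition \ref{prop:van}(1) shows that all the arrows are onto. The kernels in the first row are $H(\cI_0,\cO,\cO)$ and the last terms of the other two rows. Hence
$$H^0(\cY,\cK_J)=\WW_\lambda[J]^*\big/\big(H(\cI_0,\cO,\cO)+H(\cO,\cI_1,\cO)+H(\cO,\cO,\cI_\infty)\big).$$

Each summand consists of the sections that vanish on one of the loci $\epsilon_p\in Y_p$. That locus is reduced, and maps with irreducible domain are dense in it. By Theorem \ref{thm:kato} and \eqref{eq:g}, the three summands are therefore the annihilators of
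$$(D^u\cap\WW_\lambda)[J],\qquad g\big((\tau D^v\cap\WW_\lambda)[J]\big),\qquad(D_{w,\lambda}\cap\WW)[J].$$
Since $g$ preserves $\WW_\lambda[J]$, the intersection of these three spaces is $\cV_{u,v}^{w,\lambda}$. This proves the first statement. The second follows because $\cY$ is reduced and has no component inside $\Xi$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:proof}

We need one fact about the quantum Bruhat graph. It is due to Fulton and Woodward \cite{FW} and Postnikov \cite{Po}; see section \ref{app:path}.

\begin{lemma}\label{lem:path}
Suppose that a map $\PP^1\to X$ of degree $\beta\succcurlyeq0$ meets both $X^u$ and $B^-u''B/B$. Then there is a path of weight $\beta$ from $u$ to $u''$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The stack $\cZ$ is empty or of pure dimension $|J|+d$. Intersection numbers and Euler characteristics of classes pulled back by the $\epsilon_p$ do not depend on $\theta$, and $\epsilon_1=\ev_1$ when $\theta=0$.

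(1) Here $\dim\cZ=0$, so $\cZ$ misses the divisor of Lemma \ref{lem:tr}(1). Thus $\cY=\cZ$ is a finite set of reduced points without automorphisms. Their number is $\int_\PP\tilde N_{u,v}^{w,\lambda}$, which is the coefficient of $\prod\alpha_i^{j_i}$. By Proposition \ref{prop:span}, it is also $\dim\cV_{u,v}^{w,\lambda}$.

(2) On $\PP^j$ the class $(1-[\cO(-1)])^k$ is that of a linear subspace of codimension $k$. Its twist by $\cO(-1)$ has Euler characteristic $1$ if $k=j$, and $0$ otherwise. So $\chi(\PP,K_{u,v}^{w,\lambda}\cdot\cH^{-1})$ is the coefficient of $\prod(1-e^{-\alpha_i})^{j_i}$ in $K_{u,v}^{w,\lambda}$. By \eqref{eq:K} and Lemma \ref{lem:tr},
$$(-1)^{|J|+d}K_{u,v}^{w,\lambda}[J]=\chi\big(\cZ,\cH^{-1}(-\Delta_\infty-\partial_\infty)\big).$$
Serre duality, Proposition \ref{prop:van}(2) and Lemma \ref{lem:tr}(2) turn this into
$$K_{u,v}^{w,\lambda}[J]=\dim H^0\big(\cZ,\cK_J(-\partial_0-\Delta_0-\partial_1-\Delta_1-\Delta_*)\big).$$

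Write $\cV=\cV_{u,v}^{w,\lambda}$. We have $H^0(\cZ,\cK_J)=H^0(\cY,\cK_J)=\cV^*$. All these sections come from $M_J$, so they vanish on $\Delta_{*,\beta}$ for $|\beta|\geq2$. It remains to impose vanishing on the reduced divisor
$$F=\partial_0+\Delta_0+\partial_1+\Delta_1+\sum_i\Delta_{*,\alpha_i^\vee},$$
which has no component inside $\Xi$. Hence $K_{u,v}^{w,\lambda}[J]=\dim\cV/\cV'$, where $\cV'$ is spanned by the vectors of the points of $F$. By continuity, the general points of its components suffice. We show that $\cV'=\partial\cV$.

\smallskip
\textit{The inclusion $\partial\cV\subset\cV'$.} Let $u\to u'=us_\gamma$ be an edge of weight $\beta\preccurlyeq\lambda$. By Proposition \ref{prop:span}, the space $\cV_{u',v}^{w,\lambda-\beta}$ is spanned by the vectors of the points $(y,f)$ of $\cY_{u',v}^{w,\lambda-\beta}$ with irreducible domain and $f(0)\in B^-u'B/B$. If $\beta=0$, such a point lies in the image of $\partial_0$. If $\beta=\gamma^\vee$, a $B^-$-translate of the $T$-stable curve through $u'B$ and $uB$ has degree $\beta$ and joins $f(0)$ to $X^u$. Attach it to $f$ as a bubble carrying the marked point $0$. We get a point of $\cY\cap\Delta_0$, whose vector is $z^\beta$ times that of $(y,f)$ by \eqref{eq:vec}. The same construction works at the point $1$, with the bubble translated by $g(y)$. This proves the inclusion.

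In particular $z^\beta\cV_{u',v}^{w,\lambda-\beta}\subset\cV_{u,v}^{w,\lambda}$ for every edge, and the same is true in smaller degrees. Composing these inclusions, we find
\begin{equation}\label{eq:path}
z^\beta\,\cV_{u'',v}^{w,\lambda-\beta}\subset\partial\cV,\qquad(z-1)^\beta\,\cV_{u,v''}^{w,\lambda-\beta}\subset\partial\cV
\end{equation}
for every nonempty path of weight $\beta\preccurlyeq\lambda$ from $u$ to $u''$, respectively from $v$ to $v''$.

\smallskip
\textit{The inclusion $\cV'\subset\partial\cV$.} Take a general point of a component of $\partial_0$ or of $\Delta_{0,\beta}$, with $\beta=0$ in the first case. Let $f$ be the map on the main component, and let $f(0)\in B^-u''B/B$. Then $(u'',\beta)\neq(u,0)$, and the vector of the point lies in $z^\beta\cV_{u'',v}^{w,\lambda-\beta}$. By Lemma \ref{lem:path} and \eqref{eq:path}, it lies in $\partial\cV$. The divisors $\partial_1$ and $\Delta_1$ are treated in the same way.

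Finally, a general point of a component of $\Delta_{*,\alpha_i^\vee}$ has one bubble, attached at some $a\neq0,1,\infty$. Its vector is $(z_i-a)x$ with $x\in\cV_{u,v}^{w,\lambda-\alpha_i^\vee}$, and
$$(z_i-a)x=(1-a)\,z_ix+a\,(z_i-1)x .$$
Both terms lie in $\partial\cV$, by \eqref{eq:path} for the loops of weight $\alpha_i^\vee$ at $u$ and at $v$.
\end{proof}

\begin{remark}
The space $\cV_{u,v}^{w,\lambda}[J]$ is the kernel of the linear map
$$(g\tau)^{-1}:(D^u\cap D_{w,\lambda})[J]\longrightarrow\WW[J]/D^v[J],$$
whose matrix entries are polynomials in $\theta$. One may treat the coordinates of $\theta$ as indeterminates, so that no choice is involved. After ordering a basis of the source, the number in (1) counts the basis vectors whose images depend linearly on the images of the preceding ones. This is a counting rule of the same kind as that of \cite{La}.
\end{remark}

For $\lambda=0$ and $J=0$, only the Demazure modules $D^u=\cU(\bb^-)\sv_u$ and $D_w=\cU(\bb)\sv_w$ of $V(\rho)$ enter the formulas. They can be defined in any $V(\mu)$.

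\begin{prop}\label{prop:sharp}
Let $n\geq2$ and let $\mu$ be dominant. If part (1) of the Main Theorem holds for $\lambda=0$ with $V(\mu)$ in place of $V(\rho)$, then $\mu-\rho$ is dominant. If part (2) holds as well, then $\mu=\rho$.
\end{prop}

\begin{proof}
Put $m_i=\langle\alpha_i^\vee,\mu\rangle$. If $m_i=0$, then $D^{s_i}=V(\mu)$. For $j\neq i$ we then get $\cV_{s_i,1}^{s_j,0}=D_{s_j}\neq0$, whereas $N_{s_i,1}^{s_j,0}=0$. This proves the first claim.

Now let $\mu$ be regular and take $u=v=1$, $w=s_i$. Then $\cV=D_{s_i}$ has dimension $m_i+1$, and $\partial\cV$ is spanned by $\sv_{s_i}$ and $g\sv_{s_i}$. The structure constant is zero, so $m_i=1$.
\end{proof}

\section{Examples}

\subsection{Type $A_1$}
Here $\WW=\C^2[z]$, $\sv=e_1$ and $D^{s_1}=\C e_2+z\WW$. Take $u=v=s_1$, $w=1$ and $\lambda=\alpha_1^\vee$. Then $D^u\cap D_{w,\lambda}$ has the basis $e_2,ze_1$. For $J=0$ we found a line in the introduction, and $\partial\cV=0$. For $J=\alpha_1$ only the weight $-\rho$ survives and $g$ acts trivially, so $\cV=\C e_2$ and $\partial\cV=0$. For larger $J$ all the spaces are zero. Hence
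$$K_{s_1,s_1}^{1,\alpha_1^\vee}=1+(e^{-\alpha_1}-1)=e^{-\alpha_1}.$$

\subsection{Type $A_2$}
Take $u=v=s_1$, $w=s_2$, $\lambda=\alpha_1^\vee$ and $J=0$, so that $d=1$. The space $\WW_\lambda$ consists of the elements $A+z_1C$ with $A,C\in\mathfrak{sl}_3$. Let $P$ be the span of $e_2,e_3$, and let $E_{ab}$ be the matrix units. The three Demazure modules impose the conditions
$$\operatorname{im}A\subset P;\qquad\operatorname{im}(A+C)\subset gP;\qquad Ae_1=0,\quad C\in\C E_{12}+\C E_{13}.$$
The first and third say that $A\in\mathfrak{sl}(P)$, and the second then determines $C$. So $\dim\cV=3$.

The edges leaving $s_1$ end at $1$, $s_1s_2$ and $s_2s_1$, and only the last contributes to $\partial\cV$. It gives the line $A\in\C E_{32}$ at $u$, and the line $A+C\in\C\,gE_{32}g^{-1}$ at $v$. These lines are distinct. Thus $\dim\cV/\partial\cV=1$, and $q_1\cO^{s_2}$ occurs in $\cO^{s_1}\star\cO^{s_1}$ with coefficient $-1$.

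\subsection{Type $B_2$}
Let $\alpha_1$ be the long simple root, and take $u=v=s_1$, $w=s_2s_1$, $\lambda=0$. As $\langle\alpha_2^\vee,s_1\rho\rangle=3$, the space $D^u\cap D_{w,0}$ is the span of a twisted cubic, and its dual is the space of binary cubic forms. The equations of $gD^v$ restrict to the multiples of one nonzero quadratic form. Hence $N_{s_1,s_1}^{s_2s_1,0}=4-2=2$.

\section{Appendix}

\subsection{Proof of Lemma \ref{lem:can}}\label{app:can}

Let $M'\subset M$ be the open set of stable maps with at most one node and no automorphisms. Maps with irreducible domain have no automorphisms. On a boundary divisor we can move the node to a general point of the bubble, translating the bubble by $G$ to keep it attached, and this removes all automorphisms. So $M'$ is a smooth variety whose complement has codimension at least two. It suffices to compute in $\operatorname{Pic}M'$, which we write additively.

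Let $\pi:C\to M'$ be the universal curve, with its maps $f:C\to X$ and $\phi:C\to\PP^1$. Let $D$ run over the components of the boundary, with $\beta_D$ the degree of the bubble and $E_D\subset C$ the family of bubbles. Then $(\pi,\phi)$ is the blow-up of $M'\times\PP^1$ along the attaching points, with exceptional divisors $E_D$. With $h=\phi^*\cO(1)$, the construction of $\psi$ gives
\begin{equation}\label{eq:f}
f^*L_\mu=\pi^*\cL_\mu+\langle\lambda,\mu\rangle h-\sum_D\langle\beta_D,\mu\rangle E_D .
\end{equation}
The marked section $p$ pulls $E_D$ back to $D$ if $D\subset\Delta_p$, and to $0$ otherwise. Restricting \eqref{eq:f} to it proves (1).

The class $\frac12\sum_{\alpha\in R^+}c_1(L_\alpha)^2$ is an integral polynomial in the $c_1(L_{\varpi_i})$, because $\sum\alpha=2\rho$. It is $W$-invariant, so it vanishes in the Chow ring of $X$, which has no torsion. Apply $\pi_*f^*$ to it, using \eqref{eq:f} and the relations $h^2=0$, $\pi_*(hE_D)=0$ and $\pi_*(E_D^2)=-D$. We obtain
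\begin{equation}\label{eq:quad}
\sum_{\alpha\in R^+}\langle\lambda,\alpha\rangle\cL_\alpha=\sum_D\Big(\frac12\sum_{\alpha\in R^+}\langle\beta_D,\alpha\rangle^2\Big)D .
\end{equation}
The coefficients on the right are positive integers. This proves (2).

Let $\Sigma\subset C$ be the sum of the three marked sections. The deformation theory of stable maps gives, in $K$-theory,
\begin{equation}\label{eq:def}
T_{M'}=\pi_!f^*T_X-\pi_!\big((T_C-\pi^*T_{M'})\otimes\cO(-\Sigma)\big).
\end{equation}
The sheaf $\cO(-kE_D)|_{E_D}$ has Euler characteristic $k+1$ on each bubble. So \eqref{eq:f} gives
$$c_1(\pi_!f^*L_\alpha)=(\langle\lambda,\alpha\rangle+1)\cL_\alpha-\sum_D\frac{\langle\beta_D,\alpha\rangle(\langle\beta_D,\alpha\rangle+1)}2\,D .$$
The bundle $T_X$ is filtered by the $L_\alpha$ with $\alpha\in R^+$. Summing and using \eqref{eq:quad}, we get
$$c_1(\pi_!f^*T_X)=2\cL_\rho-\sum_D|\beta_D|D .$$

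By the tangent sequence of a blow-up \cite[section 15.4]{Fu}, we have $T_C-\pi^*T_{M'}=\phi^*T_{\PP^1}-\sum_D\mathcal{Q}_D$, where $\mathcal{Q}_D$ is a line bundle on $E_D$ of degree one on the bubbles. The line bundle $\phi^*T_{\PP^1}(-\Sigma)$ has no cohomology on any fiber of $\pi$. The sheaf $\pi_*\mathcal{Q}_D(-\Sigma)$ has rank $2$ on $D$ if the bubble is unmarked and rank $1$ otherwise, and there is no higher direct image. Thus the second term of \eqref{eq:def}, with its sign, has first Chern class $\Delta+\Delta_*$. Therefore
$$\omega_M(\Delta)=-2\cL_\rho+\sum_D|\beta_D|D-\Delta_* .$$
Adding $\sum_p\ev_p^*L_\rho$ and using (1) proves (3). \qed

\subsection{Proof of Lemma \ref{lem:tr}}\label{app:tr}

We recall some standard properties of a Bott-Samelson resolution $r:Z\to Y\subset X$ \cite[chapters 2 and 3]{BK}. The divisor $\partial Z$ has normal crossings, $Rr_*\cO_Z=\cO_Y$, $Rr_*\cO_Z(-\partial Z)=\xi_Y$, and $\omega_Z(\partial Z)\cong r^*L_{-\rho}$. Comparing weights at the fixed point of the open cell gives the equivariant form of the last statement:
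\begin{equation}\label{eq:BS}
\omega_{Z/X}(\partial Z)\cong r^*L_\rho\otimes\C_{\pm\rho},
\end{equation}
with the sign $+$ for $Y=X^u$ and $-$ for $Y=X_w$.

First let $\theta$ vary. Put $\mathcal{T}=\Theta\times\EE\times M$ and $\mathbf{B}=B^-\times B^-\times B$. We claim that
$$a:\mathbf{B}\times\mathcal{T}\to X^3,\qquad(b,t)\mapsto b\cdot\big(\epsilon_0(t),\epsilon_1(t),\epsilon_\infty(t)\big)$$
is a submersion, even when $M$ is replaced by one of its boundary strata. For fixed $y$ the map $\theta\mapsto g(y)$ is a submersion onto $U$. Since $\bb^-+\nn=\g$, the image of $da$ contains the tangent space of the middle factor. The strata are $G$-stable, and $\bb^-\oplus\bb$ together with the diagonal spans $\g\oplus\g$. So the image also maps onto the tangent space of the two outer factors. This proves the claim.

For a $\mathbf{B}$-equivariant sheaf on $X^3$, or a $\mathbf{B}$-variety over $X^3$, the pullback by $a$ is the product of $\mathbf{B}$ with the pullback to $\mathcal{T}$. Smooth base change therefore proves the analogues of (1), (3) and (4) on $\mathcal{T}$. It also shows that the relative canonical bundle of the fiber product over $\mathcal{T}$ is the pullback of $\omega_{Z_0/X}\boxtimes\omega_{Z_1/X}\boxtimes\omega_{Z_\infty/X}$. These statements descend to $\mathcal{T}/T$. Only finitely many sheaves and strata are involved, so generic flatness and generic smoothness carry them to the fiber over a general $\theta$.

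Finally, $\omega_{M_J}=\omega_M\otimes\C_{-J}\otimes\cH^{-1}$, and $\epsilon_1^*L_\rho\cong\ev_1^*L_\rho$ because $L_\rho$ is $G$-equivariant. The three characters in \eqref{eq:BS} add up to $\rho$. This gives (2). \qed

\subsection{Proof of Lemma \ref{lem:kv}}\label{app:kv}

Let $c:\cZ\to Z$ be the coarse space, which is normal and $\mathbb{Q}$-factorial. Write $K_\cZ=c^*K_Z+R$, with $R$ the ramification divisor, and put $\cL=\omega_\cZ(F)\otimes\cH$. Then $c_*\cL=\cO_Z(N)$ for a Weil divisor $N$, and $\cL\sim_{\mathbb{Q}}c^*N+R'$ with $0\leq R'\leq R$.

For small $\delta>0$, let $\Lambda$ be the effective $\mathbb{Q}$-divisor on $Z$ with $c^*\Lambda=(R-R')+(F-\delta A)$. Then
$$c^*(K_Z+\Lambda)=K_\cZ+(F-\delta A)-R'.$$
The coefficients of $F-\delta A$ are less than one, so $(Z,\Lambda)$ is Kawamata log terminal. Moreover $N-K_Z-\Lambda$ pulls back to $\cH+\delta A$, so it is nef and big. By \cite[Theorem 1-2-5 and Remark 1-2-6]{KMM}, $\cO_Z(N)$ has no higher cohomology. The lemma follows since $c_*$ is exact. \qed

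\subsection{Proof of Lemma \ref{lem:path}}\label{app:path}

After a translation by $B^-$, the curve meets $X^u$ and $X_{u''}$. By \cite[Theorem 9.1]{FW}, some $q_{\beta'}$ with $\beta'\preccurlyeq\beta$ then occurs in $\sigma^u\star\sigma^{w_0u''}$. By the symmetry of Gromov-Witten invariants, $q_{\beta'}\sigma^{u''}$ occurs in $\sigma^u\star\sigma^x$ for some $x\in W$.

The class $\sigma^x$ occurs in the $\ell(x)$-th power of $\sum_i\sigma^{s_i}$, and all structure constants are nonnegative. So $q_{\beta'}\sigma^{u''}$ occurs in the product of $\sigma^u$ with this power. The terms of the quantum Chevalley formula \cite{FW} are indexed by the edges of the quantum Bruhat graph. Hence there is a path of weight $\beta'$ from $u$ to $u''$. Appending loops of weights $\alpha_i^\vee$ raises its weight to $\beta$. \qed

\end{document}
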